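\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\OPT}{\operatorname{opt}}

\title{Streaming and Dimension Reduction Are Equivalent\\ for Diameter in Every Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A standard way to estimate the diameter or the $k$-center value of a high-dimensional pointset, under insertions and deletions, is to apply a linear map that reduces the dimension. We prove that for the diameter and for furthest point queries, this approach is essentially optimal in \emph{every} normed space.

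Suppose a randomized one-pass algorithm answers furthest point queries in a $d$-dimensional normed space $X$ within factor $\alpha$, using $s$ bits. We show that for every fixed $\eps>0$, the space $X$ embeds linearly into $\ell_\infty^m$ with distortion $(1+\eps)\alpha$, where $m=O(s\cdot\alpha d\log(2\alpha d))$. The same holds for diameter and $k$-center, with distortion $(1+\eps)(2\alpha-1)$. Conversely, such an embedding gives a deterministic algorithm for furthest point and diameter, whose space is $m$ times a polylogarithmic factor.

For every fixed $k$, it follows that $k$-center has a constant-factor estimation in polynomial space exactly in the norms that embed into $\ell_\infty^{\poly(d)}$ with constant distortion. We also obtain tight exponents for specific norms, e.g., $2^{\Theta(d/\alpha^p)}$ for $\ell_p^d$ with $p\ge2$, and $2^{\Theta(N/\alpha)}$ for the operator norm of $N\times N$ matrices. The equivalence fails for general metric spaces.
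\end{abstract}

\section{Introduction}

Random linear maps in the style of Johnson and Lindenstrauss~\cite{JL84} are a basic tool for geometric problems in high dimension. They are particularly well suited to \emph{dynamic streams}~\cite{Ind04}, where the input is a sequence of point insertions and deletions, because the map can be fixed before any point arrives. Indyk~\cite{Ind03} used them to estimate the Euclidean diameter within factor $\alpha$, by projecting onto $n^{O(1/\alpha^2)}$ random lines. Jiang, Krauthgamer and Sapir~\cite{JKS24} developed a \emph{moderate dimension reduction} for Euclidean $k$-center, and derived from it a dynamic streaming algorithm with approximation $O(\alpha)$ and space $2^{O(d/\alpha^2)}\poly(kd\log n)$. They left open whether a constant factor can be achieved in space $\poly(kd\log n)$, and pointed to the lack of lower-bound techniques that exploit deletions.

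Such techniques have since emerged for the diameter. Khanna, Padaki, Singal and Waingarten~\cite{KPSW25} showed that some $n$-point metrics require $n^{\Omega(1/\alpha)}$ space, and that every metric admits $n^{O(1/\alpha)}$ space, via an embedding into $\ell_\infty$. Padaki, Singal and Waingarten~\cite{PSW26} proved an $n^{\tilde\Omega(1/\alpha^2)}$ lower bound in Euclidean space. Giliberti and Hajiaghayi~\cite{GH26} obtained polynomial lower bounds that do not need long streams or large multiplicities.

These results concern particular spaces, and in each of them the best algorithm turns out to be an embedding. This raises a general question: \emph{is dimension reduction the only way to solve these problems in dynamic streams?} A streaming algorithm is an arbitrary randomized automaton, and it is not clear why it should contain any linear map of the underlying space. We show that it always does, whenever distances are measured by a norm. Moreover, the target dimension of this map is nearly linear in the algorithm's space.

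\subsection{Main Results}\label{sec:main}

Let $X=(\R^d,\|\cdot\|)$ be a normed space. By Auerbach's lemma, we can choose coordinates so that
\begin{equation}\label{eq:auerbach}
\forall v\in\R^d,\qquad \|v\|_\infty\le\|v\|\le\|v\|_1,
\end{equation}
and we assume this throughout. The input is a set $P\subseteq[\Delta]^d$, given as a stream of insertions and deletions, whose size never exceeds $n\le\Delta^d$. We consider three problems.
\begin{itemize}
\item In \emph{furthest point query} (FPQ), a point $y\in[\Delta]^d$ is revealed after the stream ends, and the value is $\max_{p\in P}\|p-y\|$ (or $0$ if $P$ is empty).
\item In \emph{diameter}, the value is $\max_{p,p'\in P}\|p-p'\|$.
\item In \emph{$k$-center}, the value is the least radius for which $k$ balls of $X$ cover $P$.
\end{itemize}
An \emph{$\alpha$-estimation} algorithm makes one pass, and with probability at least $2/3$ outputs a number between the value and $\alpha$ times the value. It may depend arbitrarily on $X$, and it has free access to its random bits.

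Let $\dim_\infty(X,\alpha)$ be the least $m$ for which there is a linear map $G:\R^d\to\R^m$ satisfying
\[
\forall v\in\R^d,\qquad \|v\|/\alpha\le\|Gv\|_\infty\le\|v\|.
\]
This is a classical quantity. Up to a factor of $2$, it is the number of facets needed to approximate the unit ball of $X$ within factor $\alpha$ by a symmetric polytope.

\begin{theorem}[Main Result]\label{thm:main}
For every $d$, $\alpha\ge1$ and $0<\eps<1$, there is $\Delta_0=\poly(d\alpha/\eps)$ such that the following holds in every $d$-dimensional normed space $X$. If FPQ on $[\Delta_0]^d$ has an $\alpha$-estimation algorithm that uses $s$ bits, then
\[
\dim_\infty\big(X,(1+\eps)\alpha\big)\le O\Big(s\cdot\frac{\alpha d}{\eps}\log\frac{2\alpha d}{\eps}\Big).
\]
An algorithm for the diameter implies the same bound on $\dim_\infty(X,(1+\eps)(2\alpha-1))$. So does an algorithm for $k$-center on $[k\Delta_0]^d$, and in this case $s$ can be replaced by $s/k$.
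\end{theorem}

\begin{remark}
The proof only uses streams in which every point is inserted at most once and deleted at most once. It does not reduce to linear sketches, and it applies to the one-way communication version of each problem.
\end{remark}

The converse direction is easy, and a randomized algorithm for the diameter in $\ell_\infty^m$ already appears in~\cite{KPSW25}. We give a deterministic one in Section~\ref{sec:alg}.

\begin{theorem}[Streaming Algorithm]\label{thm:alg}
Let $m=\dim_\infty(X,\alpha)$ and $0<\eps<1$. FPQ and diameter have deterministic $(1+\eps)\alpha$-estimation algorithms that use $m\cdot\poly(\eps^{-1}\log(nd\alpha\Delta))$ bits. For every fixed $k$, there is an $O(\alpha)$-estimation algorithm for $k$-center that uses $\poly(m\log(nd\alpha\Delta))$ bits.
\end{theorem}

Together, these theorems determine the space complexity of FPQ in every norm, up to a $\poly(d\log\Delta/\eps)$ factor in the space and a $1+\eps$ factor in the approximation.\footnote{We may assume $\alpha\le d$, because $\dim_\infty(X,d)=d$ by \eqref{eq:auerbach}.} They also show that, up to these factors, randomization does not help. For the diameter, the approximation factors in the two directions differ by a further factor of less than $2$. Since $\log n\le d\log\Delta$, we immediately get an answer to the question of~\cite{JKS24} in every norm.

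\begin{corollary}\label{cor:dichotomy}
Let $(X_d)_d$ be a family of normed spaces with $\dim X_d=d$, and fix $k\ge1$. Then $k$-center in $X_d$ has an $O(1)$-estimation algorithm using $\poly(d\log(n\Delta))$ bits if and only if $\dim_\infty(X_d,O(1))\le\poly(d)$. The same holds for diameter and FPQ.
\end{corollary}

The closest result of this kind that we know is due to Andoni, Krauthgamer and Razenshteyn~\cite{AKR18}. They showed that the distance between two points in a norm can be sketched with constant size and approximation if and only if the norm embeds linearly into $\ell_{1-\eps}$ with constant distortion. Their problem, target space and proof are all different from ours.

\subsection{Application: Tight Bounds for Specific Norms}

Theorem~\ref{thm:main} turns a streaming lower bound into a tail estimate for linear functionals. Table~\ref{tab:norms} lists three examples, each proved in a few lines. The top-$t$ norm of a vector is the sum of its $t$ largest absolute values.

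\begin{table}[t]
\centering
\caption{Space complexity of $\alpha$-estimation for FPQ and diameter, for $\alpha\ge6$ and a sufficiently large $\Delta=\poly(d\alpha)$, omitting $\poly(d\alpha)$ factors. The lower bounds hold also for $k$-center, on a grid larger by factor $k$ and with an extra factor $k$ in the space.}\label{tab:norms}
\medskip
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|l|}
\hline
norm & space & reference\\ \hline\hline
every norm $X$ & $\dim_\infty(X,\Theta(\alpha))$ & Theorems~\ref{thm:main} and~\ref{thm:alg}\\ \hline
$\ell_p^d$, fixed $2\le p<\infty$ & $2^{\Theta(d/\alpha^p)}$ & Section~\ref{sec:norms}\\ \hline
operator norm on $\R^{N\times N}$ & $2^{\Theta(N/\alpha)}$ & Section~\ref{sec:norms}\\ \hline
top-$t$ norm, $\alpha\le t\le d^{1/3}$ & $d^{\Theta(t/\alpha)}$ & Section~\ref{sec:norms}\\ \hline
\end{tabular}
\end{table}

The case $p=2$ shows that the exponent $d/\alpha^2$ in the algorithm of~\cite{JKS24} is optimal. The general theorem does not follow by restricting to Euclidean subspaces. For example, when $p>2$, nearly Euclidean subspaces of $\ell_p^d$ have dimension only $O(d^{2/p})$~\cite{FLM77}, whereas our exponent is linear in $d$.

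Our results have two limitations. First, the hard inputs may contain up to $\Delta^d$ points, so we characterize the dependence on $d$, and not the dependence on $n$ when $n$ is much smaller. Written in terms of $n$, our Euclidean bound loses a $\log\log n$ factor in the exponent, and it does not subsume~\cite{PSW26}. Second, our $k$-center algorithm has polynomial space only for fixed $k$, and we leave the optimal dependence on $k$ open.

\subsection{General Metric Spaces}

For the random metrics studied in~\cite{KPSW25}, streaming the diameter and embedding into $\ell_\infty$ are both hard. One may thus suspect that the equivalence holds in all metric spaces. This is false, even if nonlinear embeddings are allowed.

\begin{proposition}\label{prop:metric}
For every integer $t\ge3$ and prime $q\ge3$, there is a metric space on $q^{t^2}$ points in which FPQ can be solved exactly using $O(4^t\log q)$ bits, while every embedding into $\ell_\infty^m$ with distortion less than $t/2$ has $m\ge q^2/16$.
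\end{proposition}

\section{Technical Overview}

We outline the proof of Theorem~\ref{thm:main} for FPQ, ignoring discretization.

\paragraph{A Volume Defined by the Algorithm.}
We start from the index-coding game~\cite{BBJK06} that was used for the diameter in~\cite{KPSW25}. Alice inserts a random subset of the grid, and Bob deletes the points that he knows about. Let $F(A)$ be the entropy of the memory state, given Alice's input outside the region $A$. This function is monotone, submodular and at most $s$. (Submodularity is a standard tool in index coding, see e.g.~\cite{BKL13}.) By correctness of the algorithm, a point $x$ with $\|x-y\|>\alpha$ adds a constant to the value of $F$ on the unit ball around $y$. These are the only properties of the algorithm that we use.

\paragraph{A Surface Measure.}
Think of $F$ as a volume, grow a ball around $y$, and charge each increase of $F$ to the point that causes it. This is Edmonds' greedy procedure~\cite{Edm70}, and it yields a measure of total mass at most $s$. Every charged point lies on the boundary of a ball, where it has an outer normal, namely, a functional of dual norm $1$. Averaging over $y$, we obtain a measure $\sigma$ on functionals that does not depend on any query. Our embedding consists of independent samples from $\sigma$.

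\paragraph{Moving and Growing a Ball.}
The key step shows that $\sigma$ detects every vector $v=x-y$ of norm slightly above $\alpha$. Move a ball from $x$ to $y$ in unit time, and simultaneously increase its radius from $0$ to $1$. The ball initially contains $x$, and at the end it is missing a constant amount of information about $x$. Hence a constant amount of information must cross its boundary outward along the way. The boundary point with normal $u$ moves outward at speed $1-u(v)$, so it can leave points behind only if $u(v)>1$. By submodularity, the total loss is at most
\[
\int \big(u(v)-1\big)_+\,d\sigma(u).
\]
It follows that a random functional from $\sigma$ satisfies $u(v)>1$ with probability $\Omega(1/(\alpha s))$, which is what we need. The growth of the radius is essential. Without it, we would only get a lower bound on the mean of $|u(v)|$, which says nothing once $s\ge\sqrt d$.

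\paragraph{Discretization.}
On a grid the ball moves in finite steps, and the normal of a non-smooth ball might change within a single step. We therefore replace the norm by its average over a small random shift.

\section{From Streaming Algorithms to Polymatroids}\label{sec:poly}

A \emph{polymatroid} is a monotone submodular function $F$ on the subsets of a finite set, with $F(\emptyset)=0$. We write $F(A\mid C)=F(A\cup C)-F(C)$. This quantity is nondecreasing in $A$ and nonincreasing in $C$, and $F(\,\cdot\mid C)$ is again a polymatroid. Consequently,
\begin{equation}\label{eq:triangle}
F(A\mid C)\le F(A\mid B\cup C)+F(B\mid C)\le F(A\mid B)+F(B\mid C).
\end{equation}

Let $B(y,r)=\{z\in\Z^d:\|z-y\|\le r\}$. To treat all three problems together, set $k=1$ for FPQ and diameter, and define
\[
D=\alpha\quad\text{for FPQ},\qquad D=2\alpha-1\quad\text{for diameter and $k$-center}.
\]

\begin{lemma}\label{lem:poly}
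Let $0<\eps<1$ and $r>4d/\eps$, and let $Q\subset\Z^d$ be a cube of side $W$. Suppose there is an $s$-bit $\alpha$-estimation algorithm on $[\Delta]^d$, where $\Delta\ge c_0k(W+\alpha r)$ for a suitable absolute constant $c_0$. Then there is a polymatroid $F$ on $\bigcup_{y\in Q}B(y,r)$ such that
\begin{enumerate}
\item[(a)] $\E[F(B(y,r))]\le s/k$ for a uniformly random $y\in Q$; and
\item[(b)] $F(x\mid B(y,r))\ge1/13$ for all $x,y\in Q$ with $\|x-y\|\ge(1+\eps)Dr$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U=[\Delta]^d$, and let $(Z_z)_{z\in U}$ be independent uniform bits. Insert the points $\{z:Z_z=1\}$ in a fixed order. Let $M$ be the resulting memory state, and let $\omega$ denote all the random bits of the algorithm. For $A\subseteq U$, define
\[
F_0(A)=H(M\mid Z_{U\setminus A},\omega)\le s.
\]
Since $M$ is determined by $(Z,\omega)$, we have $F_0(\emptyset)=0$. For $x\notin A$,
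\begin{equation}\label{eq:marginal}
F_0(x\mid A)=I\big(M;Z_x\mid Z_{U\setminus(A\cup\{x\})},\omega\big)=1-H\big(Z_x\mid M,Z_{U\setminus(A\cup\{x\})},\omega\big).
\end{equation}
This quantity is nonnegative and nonincreasing in $A$, so $F_0$ is a polymatroid.

Place $k$ translates $Q_1,\dots,Q_k$ of $Q$ along the first axis, at distance more than $4\alpha(r+2d)$ from each other and from the boundary of $U$. Draw $y_j\in Q_j$ uniformly and independently, and let $B_j=B(y_j,r)$. Then
\[
\sum_{i=1}^k F_0(B_i\mid B_1\cup\dots\cup B_{i-1})\le s.
\]
We can thus fix an index $i$ and all the centers $y_j$, $j\ne i$, so that $C=B_1\cup\dots\cup B_{i-1}$ satisfies $\E_{y_i}[F_0(B_i\mid C)]\le s/k$. Identify $Q$ with $Q_i$, and let $F=F_0(\,\cdot\mid C)$. This gives (a).

To prove (b), fix $x$ and $y$, and let $A=C\cup B(y,r)$. We show that $Z_x$ can be guessed with probability at least $2/3$ from $M$, $\omega$ and the bits outside $A\cup\{x\}$. Fano's inequality and \eqref{eq:marginal} then give $F(x\mid B(y,r))=F_0(x\mid A)\ge1-H(1/3)>1/13$.

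For FPQ we have $C=\emptyset$. Continue the stream by deleting every present point outside $A\cup\{x\}$, and then query $y$. The value is at most $r$ if $Z_x=0$, and exceeds $\alpha r$ if $Z_x=1$. Hence a correct output reveals $Z_x$.

For diameter and $k$-center, let $p_j=y_j+(\lfloor r\rfloor+1)e_1$ for $j\ne i$. Let $p_i$ be the coordinatewise rounding of $y-(r+d)\frac{x-y}{\|x-y\|}$. By \eqref{eq:auerbach}, rounding moves a point by at most $d/2$, and thus
\[
r<\|p_i-y\|\le r+2d,\qquad \|x-p_i\|\ge\|x-y\|+r\ge2\alpha r+\eps(2\alpha-1)r>2\alpha(r+2d).
\]
All the points $p_j$ lie outside $A\cup\{x\}$. Continue the stream so that they become the only present points outside $A\cup\{x\}$. If $Z_x=0$, the final set is covered by $k$ balls of radius $r+2d$. If $Z_x=1$, it contains the $k+1$ points $x,p_1,\dots,p_k$, whose pairwise distances exceed $2\alpha(r+2d)$. The values in the two cases differ by a factor larger than $\alpha$, both for $k$-center and for diameter. Again, a correct output reveals $Z_x$.
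\end{proof}

\section{From Polymatroids to Dimension Reduction}\label{sec:dimred}

In this section, we prove Theorem~\ref{thm:main}. We first state a distributional version, which saves a factor of $d$ and is more convenient for applications. A \emph{functional} always means a linear map $u:\R^d\to\R$ that satisfies $|u(v)|\le\|v\|$ for all $v$.

\begin{theorem}\label{thm:dist}
Let $0<\eps\le1/13$. Suppose that one of the three problems has an $s$-bit $\alpha$-estimation algorithm on $[k\Delta_0]^d$, for a suitable $\Delta_0=\poly(d\alpha/\eps)$. Then there is a random functional $u$ such that
\[
\forall v\in\R^d,\qquad \Pr\Big[u(v)\ge\frac{\|v\|}{(1+6\eps)D}\Big]\ge\pi,\qquad\text{where }\ \pi=\frac{\eps k}{200Ds}.
\]
\end{theorem}

\paragraph{Parameters.}
Set
\[
\lambda=d/\eps,\qquad b=\lceil2D\lambda\rceil,\qquad J=db,\qquad \rho_j=(\eps J+j)\lambda\quad(0\le j\le J),
\]
and let $r=\rho_J=(1+\eps)J\lambda>4d/\eps$. Our ball will make $J$ steps, and its radius will grow by $\lambda$ in each step. Call $a\in\Z^d$ a \emph{step vector} if
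\[
(1+\eps)^2D\lambda\le\|a\|\le2D\lambda .
\]
By \eqref{eq:auerbach}, every step vector has $\|a\|_\infty\le b$.

Let $Y=\{1,\dots,2dJb\}^d$, and let $Q$ be the cube obtained by extending $Y$ by $Jb$ on every side. Then
\begin{equation}\label{eq:window}
|Q|/|Y|=(1+1/d)^d\le e .
\end{equation}
All these parameters, including the side of $Q$, are $\poly(d\alpha/\eps)$. Hence Lemma~\ref{lem:poly} applies for a suitable $\Delta_0$, and we fix the polymatroid $F$ that it provides.

\paragraph{The Smoothed Norm.}
Let $\xi$ be uniform in $\{-J,\dots,J\}^d$, and define $\phi(w)=\E\|w+\xi\|$. Since $\E\xi=0$ and $\|\xi\|\le dJ=\rho_0$,
\begin{equation}\label{eq:phi}
\phi(w)\ge\|w\|\qquad\text{and}\qquad\phi(0)\le\rho_0 .
\end{equation}
The smoothed ball of radius $\rho$ around $y$ is $K(y,\rho)=\{y+w:\ w\in\Z^d,\ \phi(w)\le\rho\}$. It is contained in $B(y,\rho)$.

\paragraph{The Random Functional.}
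Order the points $w\in K(0,r)$ by increasing value of $\phi(w)$, breaking ties in a fixed way, and denote this order by $\prec$. For $y\in Q$, define
\[
\sigma_y(w)=F\big(y+w\ \big|\ \{y+w':w'\prec w\}\big)\ge0,\qquad \sigma(w)=\frac1{|Q|}\sum_{y\in Q}\sigma_y(w).
\]
The sum $\sum_w\sigma_y(w)$ telescopes to $F(K(y,r))\le F(B(y,r))$. Therefore, by Lemma~\ref{lem:poly}(a),
\begin{equation}\label{eq:mass}
\sum_w\sigma(w)\le s/k .
\end{equation}
For every $z\in\Z^d$, fix a functional $u_z$ with $u_z(z)=\|z\|$. Draw $w$ with probability proportional to $\sigma(w)$,\footnote{Inequality \eqref{eq:crossings} below shows that $\sigma$ is not identically zero.} and independently draw $\zeta$ uniformly from $\{-J-b,\dots,J+b\}^d$. Our random functional is $u=u_{w+\zeta}$.

\medskip
We need two claims. The first bounds the information that is lost when a ball is replaced by another set.

\begin{claim}\label{clm:loss}
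Let $K=K(y,\rho)$ for $y\in Q$ and $\rho\le r$. For every set $K'$ in the domain of $F$,
\[
F(K\mid K')\le\sum_{w:\ y+w\in K\setminus K'}\sigma_y(w).
\]
\end{claim}

\begin{proof}
Add the points $y+w$ of $K$ to $K'$ one at a time, in the order $\prec$. A point that is already in $K'$ does not change $F$. When any other point $y+w$ is added, the current set contains $y+w'$ for all $w'\prec w$, because $K-y$ is a prefix of the order. By submodularity, $F$ increases by at most $\sigma_y(w)$.
\end{proof}

The second claim bounds how many times a given offset $w$ can be left behind by the moving ball. For a step vector $a$, let
\[
N_a(w)=\big|\{0\le j<J:\ \phi(w)\le\rho_j\ \text{ and }\ \phi(w+a)>\rho_{j+1}\}\big| .
\]

\begin{claim}\label{clm:count}
For every step vector $a$ and every $w$,
\[
N_a(w)\le\frac{2eD}{\eps}\cdot\Pr_\zeta\big[u_{w+\zeta}(a)>(1-\eps)\lambda\big].
\]
\end{claim}

\begin{proof}
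Let $t=\phi(w+a)-\phi(w)$. An index $j$ is counted only if $\rho_j$ lies in $[\phi(w),\phi(w)+t-\lambda)$, and consecutive radii differ by $\lambda$. If $t\le\lambda$ then $N_a(w)=0$, and we are done. Otherwise,
\begin{equation}\label{eq:count}
N_a(w)\le\frac t\lambda\le\frac{t-(1-\eps)\lambda}{\eps\lambda}.
\end{equation}
Every $z\in\Z^d$ satisfies $\|z\|-\|z-a\|\le u_z(z)-u_z(z-a)=u_z(a)$. Apply this to $z=w+a+\xi$ and take expectations. Since $u_z(a)\le\|a\|\le2D\lambda$, we get
\[
t-(1-\eps)\lambda\le\E_\xi\big[u_{w+a+\xi}(a)-(1-\eps)\lambda\big]\le2D\lambda\cdot\Pr_\xi\big[u_{w+a+\xi}(a)>(1-\eps)\lambda\big].
\]
The vector $a+\xi$ is uniform on a subcube of the support of $\zeta$, and the sizes of the two cubes differ by a factor of at most $(1+b/J)^d\le e$. Thus, replacing $a+\xi$ by $\zeta$ decreases the last probability by a factor of at most $e$. Plugging into \eqref{eq:count} proves the claim.
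\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Fix a step vector $a$. We first show that
\begin{equation}\label{eq:step}
\Pr\big[u(a)>(1-\eps)\lambda\big]\ge\pi .
\end{equation}
Let $y\in Y$ and $x=y+Ja$. For $0\le j\le J$, define
\[
y_j=x-ja\in Q,\qquad K_j=K(y_j,\rho_j).
\]
By \eqref{eq:phi}, we have $x\in K_0$ and $K_J\subseteq B(y,r)$. In addition, $\|x-y\|\ge(1+\eps)^2DJ\lambda=(1+\eps)Dr$. Lemma~\ref{lem:poly}(b) and the triangle inequality \eqref{eq:triangle} now give
\[
\frac1{13}\le F(x\mid B(y,r))\le F(K_0\mid K_J)\le\sum_{j=0}^{J-1}F(K_j\mid K_{j+1}).
\]
Since $y_{j+1}=y_j-a$, the point $y_j+w$ belongs to $K_j\setminus K_{j+1}$ exactly when $\phi(w)\le\rho_j$ and $\phi(w+a)>\rho_{j+1}$. By Claim~\ref{clm:loss},
\[
\frac1{13}\le\sum_{j=0}^{J-1}\ \sum_{\substack{w:\ \phi(w)\le\rho_j\\ \phi(w+a)>\rho_{j+1}}}\sigma_{y_j}(w).
\]
Average this over a uniformly random $y\in Y$. Each $y_j$ is then uniform on a translate of $Y$ inside $Q$, so $\E[\sigma_{y_j}(w)]\le e\,\sigma(w)$ by \eqref{eq:window}. We obtain
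\begin{align}
\frac1{13}&\le e\sum_w\sigma(w)N_a(w)\label{eq:crossings}\\
&\le\frac{2e^2D}{\eps}\sum_w\sigma(w)\Pr_\zeta\big[u_{w+\zeta}(a)>(1-\eps)\lambda\big]&&\text{by Claim~\ref{clm:count}}\nonumber\\
&\le\frac{2e^2D}{\eps}\cdot\frac sk\cdot\Pr\big[u(a)>(1-\eps)\lambda\big]&&\text{by \eqref{eq:mass}.}\nonumber
\end{align}
Since $26e^2<200$, this proves \eqref{eq:step}.

Now let $v$ be an arbitrary unit vector. Set $L=((1+\eps)^2D+\eps)\lambda$, and let $a$ be the coordinatewise rounding of $Lv$. Then $\|a-Lv\|\le d=\eps\lambda$, so $a$ is a step vector. Every functional $u$ satisfies
\begin{equation}\label{eq:round}
u(a)>(1-\eps)\lambda\quad\Longrightarrow\quad u(v)\ge\frac{(1-2\eps)\lambda}{L}\ge\frac1{(1+6\eps)D},
\end{equation}
where the last inequality uses $\eps\le1/13$. The theorem follows from \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Draw $m=\lceil\pi^{-1}d\ln(2b+2)\rceil$ independent copies $u_1,\dots,u_m$ of the random functional. There are at most $(2b+1)^d$ step vectors, and $(2b+1)^d(1-\pi)^m<1$. By \eqref{eq:step} and a union bound, there is an outcome in which every step vector $a$ has some $i$ with $u_i(a)>(1-\eps)\lambda$. By \eqref{eq:round}, the map $Gv=(u_1(v),\dots,u_m(v))$ then satisfies
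\[
\forall v\in\R^d,\qquad \frac{\|v\|}{(1+6\eps)D}\le\|Gv\|_\infty\le\|v\| .
\]
Its target dimension is $m=O\big(\frac sk\cdot\frac{\alpha d}{\eps}\log\frac{2\alpha d}{\eps}\big)$. Replacing $\eps$ by $\eps/13$ completes the proof.
\end{proof}

\section{Streaming Algorithm via Dimension Reduction}\label{sec:alg}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $G$ be a map that attains $m=\dim_\infty(X,\alpha)$. By \eqref{eq:auerbach}, its entries are at most $1$ in absolute value. Rounding them to multiples of $\eps/(d\alpha)$ changes $\|Gv\|_\infty$ by at most $\eps\|v\|/\alpha$. After scaling, we may thus assume that $G$ has integer entries of magnitude $O(d\alpha/\eps)$ and distortion $(1+O(\eps))\alpha$. The algorithm has $G$ built in; storing it explicitly would take $O(md\log(2d\alpha/\eps))$ additional bits.

\paragraph{FPQ and Diameter.}
Let $t$ be the smallest positive even integer with $(1+\eps)^t\ge n$. For every row $g_i$ of $G$, maintain the power sums $\sum_{p\in P}g_i(p)^j$ for $0\le j\le t$. These are easily updated on insertions and deletions, and they fit in the claimed space. From them, we can compute for every $z\in\R$ the quantity
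\[
\Big(\sum_{p\in P}(g_i(p)-z)^t\Big)^{1/t}\in[1,1+\eps]\cdot\max_{p\in P}|g_i(p)-z| .
\]
For FPQ, set $z=g_i(y)$ and take the maximum over $i$. For the diameter, minimize over half-integers $z$ to approximate half the width of $g_i(P)$, and take the maximum over $i$. Either way, we get the corresponding value of $G(P)$ in $\ell_\infty^m$ within factor $1+\eps$. It remains to rescale the output and $\eps$.

\paragraph{$k$-Center.}
Normalize $G$ so that it is non-expanding, and let $h=\min\{m,\binom{k+1}2\}$. Project $G(P)$ onto each set of $h$ coordinates. On each projection, run the low-dimensional Euclidean algorithm of~\cite{BBM23}, which achieves a constant factor in polylogarithmic space when $h$ and $k$ are fixed. Repeat it $O(\log m)$ times to make all the runs correct simultaneously, and output the largest estimate, suitably scaled.

Every projection has Euclidean $k$-center value at most $\sqrt h\cdot\OPT$, where $\OPT$ is the $k$-center value of $P$ in $X$. Conversely, if $\OPT>0$ then furthest-first traversal~\cite{Gon85} finds $k+1$ points of $P$ with pairwise distances at least $\OPT$. Each pair differs by $\Omega(\OPT/\alpha)$ in some coordinate of $G$. A projection that contains one such coordinate for every pair has value $\Omega(\OPT/\alpha)$.
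\end{proof}

\section{Tight Bounds for Specific Norms}\label{sec:norms}

In this section, we prove the bounds in Table~\ref{tab:norms}. All three norms satisfy \eqref{eq:auerbach}. For the upper bounds, we construct embeddings with distortion at most $2\alpha/3$ and apply Theorem~\ref{thm:alg}. For the lower bounds, we use the following consequence of Theorem~\ref{thm:dist}, obtained by setting $\eps=1/13$ and averaging over $v$.

\begin{corollary}\label{cor:tail}
Let $\beta=3\alpha$. Suppose $v$ is a random unit vector of $X$ such that every functional $u$ has $\Pr[u(v)\ge1/\beta]\le\delta$. Then $\alpha$-estimation on $[k\Delta_0]^d$ requires $\Omega(k/(\alpha\delta))$ bits, for each of the three problems.
\end{corollary}

\paragraph{The $\ell_p$ Norm.}
Let $q=p/(p-1)\in(1,2]$, and let $v$ have independent uniform entries in $\{\pm d^{-1/p}\}$. Since $\ln\cosh x\le|x|^q$, every $u$ with $\|u\|_q\le1$ satisfies $\ln\E e^{\theta u(v)}\le\theta(\theta/d)^{q-1}$. Markov's inequality with $\theta=d/(2\beta)^{p-1}$ gives $\delta=\exp(-d/(2\beta)^p)$.

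For the upper bound, split the coordinates into $h=\min\{d,\lfloor(\alpha/3)^p\rfloor\}$ nearly equal blocks. The largest norm of a block is within factor $h^{1/p}$ of $\|v\|_p$. The norm of each block is captured within factor $2$ by a $\frac12$-net of its dual ball, which has at most $5^{\lceil d/h\rceil}$ elements.

\paragraph{The Operator Norm.}
Let $v=ab^\top$, where $a$ and $b$ are independent and uniform in $\{\pm N^{-1/2}\}^N$. Every functional is a convex combination of maps $v\mapsto x^\top vy$ for Euclidean unit vectors $x,y$. By convexity, it suffices to bound the exponential moment of these maps. The variables $\langle a,x\rangle$ and $\langle b,y\rangle$ are sub-Gaussian with variance proxy $1/N$, and thus for $0<\theta<N$,
\[
\E e^{\theta\langle a,x\rangle\langle b,y\rangle}\le\E e^{\theta^2\langle a,x\rangle^2/(2N)}\le(1-\theta^2/N^2)^{-1/2}.
\]
Taking $\theta=N/2$ gives $\delta=2e^{-N/(2\beta)}$.

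For the upper bound, split the matrix into $h\times h$ nearly equal blocks, where $h=\min\{N,\lfloor\alpha/6\rfloor\}$. The largest norm of a block is within factor $h$ of the norm of the matrix. The norm of each block is captured within factor $4$ by the maps $x^\top vy$, with $x$ and $y$ taken from $\frac12$-nets. There are at most $25^{\lceil N/h\rceil}$ such maps per block.

\paragraph{The Top-$t$ Norm.}
Let $v$ be the average of $t$ independent and uniformly random standard basis vectors, so $\|v\|=1$. Every functional has $\|u\|_\infty\le1$ and $\|u\|_1\le t$, and thus $\E e^{\theta t\,u(v)}\le(1+te^\theta/d)^t$ for $\theta\ge0$. Taking $e^\theta=d/(t\beta)$ gives $\delta=(et\beta/d)^{t/\beta}=d^{-\Omega(t/\alpha)}$.

For the upper bound, let $j=\lceil3t/(2\alpha)\rceil$. The top-$j$ norm is within factor $t/j$ of the top-$t$ norm, and it is a maximum of at most $(2d)^j$ functionals.

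\section{A Separation for General Metric Spaces}

The algorithm below expands the determinant of a difference of two matrices. G\"o\"os, Harms, Imbach and Sokolov~\cite{GHIS25} used this idea to bound the sign-rank of Hamming distance.

\begin{proof}[Proof of Proposition~\ref{prop:metric}]
Consider the $t\times t$ matrices over $\F_q$, with distance $\operatorname{rank}(x-y)$.

\paragraph{Algorithm.}
Draw a uniformly random function $h$ from these matrices to $\F_q$. For each of the at most $4^t$ minors $\mu$, including the empty minor $\mu\equiv1$, maintain $\sum_{x\in P}h(x)\mu(x)$. For fixed $y$, every minor of $x-y$ is a linear combination of minors of $x$. Given the query $y$, we can therefore compute $\sum_{x\in P}h(x)\mu(x-y)$ for every $\mu$. This sum is zero if $\mu(x-y)=0$ for all $x\in P$, and it is uniform in $\F_q$ otherwise. Output the largest order of a minor whose sum is nonzero, or $0$ if there is none. The output equals $\max_{x\in P}\operatorname{rank}(x-y)$ with probability at least $1-1/q\ge2/3$.

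\paragraph{Embeddings.}
Consider the random walk $x\mapsto x+ab^\top$, for uniform $a,b\in\F_q^t$. Its steps have length at most $1$. The character indexed by a matrix $R$ has eigenvalue $q^{-\operatorname{rank}R}$, so all nontrivial eigenvalues lie in $[0,1/q]$. By the expander mixing lemma, if two sets are at distance more than $1$, then the product of their densities is at most $q^{-2}$. It follows that a $1$-Lipschitz function differs from its median by more than $1$ on at most a $4/q^2$ fraction of the points. It thus differs by more than $2$ on at most an $8/q^2$ fraction of the pairs.

More than half of the pairs are at distance $t$. In a non-expanding embedding with distortion less than $t/2$, each such pair differs by more than $2$ in some coordinate. Hence $m\ge q^2/16$.
\end{proof}

\end{document}
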